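\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\ww}{\mathsf{w}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\Var}{Var}
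\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Reconstruction of the height function of random tilings\\ from arbitrarily weak observations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
We consider uniformly random lozenge and domino tilings that are seen only through noisy or sparse observations of the tiles. We prove that the height function can be recovered up to a bounded error, however weak the observations are. In particular, if each tile of a simply connected domain is revealed with probability $p$, then the height at any point can be estimated with mean square error at most $1/p$ for lozenges and $3/p$ for dominoes, whatever the size and shape of the domain. For the translation invariant Gibbs measures we also recover the Gaussian free field limit. We compute the large distance error exactly for Gamma distributed noise, and to leading order for strong Gaussian noise. These models lie at the marginal point of the Kosterlitz--Thouless type theory of measured height fields, and our results show that they have no weak measurement phase. The proof is non-perturbative. It rests on a local formula for the signed number of double-dimer loops and on an integration by parts for Gamma variables.
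\end{abstract}

\section{Introduction}
\label{sec:intro}
Let $\LL$ be the honeycomb or the square lattice, with its vertices coloured black and white. We call a finite induced subgraph $G$ of $\LL$ a \emph{region} if it has a perfect matching and contains every vertex enclosed by one of its cycles. The lozenge and domino tilings of a simply connected domain are the perfect matchings of a region. We identify a matching with its indicator function $\eta$ on the edges of $\LL$. A face of $\LL$ is \emph{interior} if all its vertices belong to $G$. Given a reference matching $\eta^0$, the height function of $\eta$ is the function on faces that vanishes off the interior faces and satisfies
\begin{equation}
\label{eq:height}
h_y-h_x=\eta_e-\eta^0_e
\end{equation}
whenever the step from $x$ to $y$ crosses the edge $e$ with its white endpoint on the right. For a uniformly random $\eta$ the height function is typically rough. Its variance grows logarithmically, and its scaling limit is the Gaussian free field (GFF) \cite{Ke01,KOS06}.

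In this article $\eta$ is hidden, and we see it only through a \emph{channel}, that is, a pair $Q=(Q_0,Q_1)$ of probability measures on a common space. Given $\eta$, the observations $Y_e$ are independent and $Y_e$ has law $Q_{\eta_e}$. The smallest mean square error with which a quantity $F$ can be estimated from them is
\[
\mmse(F\mid Y):=\E\big[(F-\E[F\mid Y])^2\big].
\]
We ask whether this error stays bounded for the height function as the system grows.

For general height models the answer is expected to depend on the strength of the observations. Nahum and Jacobsen \cite[Section V]{NJ25} describe a transition of Kosterlitz--Thouless type between a phase in which the conditioned height remains rough and a phase in which it is pinned. The same field theory governs the charge sharpening transition of monitored quantum circuits \cite{Ag22,Ba22}. The heuristic is as follows. A local observable couples both to the gradient of the coarse grained height and to $\cos(2\pi h)$. If the latter has scaling dimension $\Delta$, weak observations are irrelevant for $\Delta>1$ and relevant for $\Delta<1$. Uniform tilings have $\Delta=1$ at every non-extremal slope, so they are exactly marginal in this classification. Observing the gradient stiffens the field and should push $\Delta$ below $1$. One therefore expects that tilings have no rough phase at all, with pinning setting in at a length that is exponentially large in the inverse strength of the observations. We prove that the height is indeed pinned for every channel with $Q_0\neq Q_1$.

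\begin{remark}
The effect is invisible in the Gaussian approximation. If $h$ is a lattice GFF and its gradient is observed with independent Gaussian noise, then the conditional law is a shifted GFF with a larger stiffness, and the error still grows logarithmically.
\end{remark}

\subsection{Main results}
\label{sec:main}
We measure the strength of a channel by its Fisher information at the prior probability $t\in(0,1)$,
\begin{equation}
\label{eq:fisher}
\Ical_Q(t):=\int\frac{(dQ_1-dQ_0)^2}{(1-t)\,dQ_0+t\,dQ_1},\qquad I_-:=\inf_t\Ical_Q(t),\qquad I_+:=\sup_t\Ical_Q(t).
\end{equation}
We have $I_->0$ whenever $Q_0\ne Q_1$. Three examples will be used; the bounds are proved in Lemma \ref{lem:examples}.
\begin{itemize}
\item Each tile is revealed independently with probability $p$. Then $I_-\ge p$.
\item $Y_e$ is $\eta_e$ plus centred Gaussian noise of variance $s$. Then $1/I_-\le s+\frac14$ and $1/I_+\ge s-\frac12$.
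\item The \emph{Gamma channel} with parameter $\alpha>0$: $Y_e$ has the Gamma distribution with shape $\alpha+\eta_e$ and scale $1$. Then $I_-\ge1/(\alpha+1)$, and $I_+\le1/(\alpha-1)$ if $\alpha>1$.
\end{itemize}

\begin{maintheorem}[Reconstruction in arbitrary regions]
\label{thm:A}
Let $\eta$ be a uniformly random perfect matching of a region $G$, and observe its edges through a channel with $Q_0\ne Q_1$. Then for every face $x$,
\[
\mmse(h_x\mid Y)\le\kappa\Big(1+\frac1{I_-}\Big),
\]
where $\kappa=1/2$ on the honeycomb lattice and $\kappa=\sqrt2$ on the square lattice. In particular, if each tile is revealed with probability $p$, the error is at most $1/p$ for lozenges and at most $3/p$ for dominoes.
\end{maintheorem}

\begin{remark}
The conditional law of $\eta$ is again a dimer measure, so the optimal estimator is obtained by inverting a Kasteleyn matrix. The theorem also has a dynamical reading. Freeze each tile with probability $p$ and resample all the other tiles uniformly. Then the height at any point changes by $O(p^{-1/2})$ in $L^2$.
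\end{remark}

In the whole plane we obtain sharp results. By a \emph{liquid Gibbs measure} we mean a translation invariant ergodic Gibbs measure for uniform weights whose slope is not extremal. There is exactly one for each such slope \cite{KOS06,Sh05}. Height differences are defined by \eqref{eq:height}, with any fixed matching $\eta^0$ of $\LL$.

It suffices to observe a subset of the edges, which we call \emph{rungs}. On the honeycomb lattice the rungs are the edges in one of the three directions. On the square lattice they are the north and east edges of the white vertices. The results involve a constant $V\in(0,\infty)$, defined in \eqref{eq:V}, which is the speed of the growth process studied in \cite{BF14,To17}. On the honeycomb lattice it equals
\begin{equation}
\label{eq:speed}
V=\frac{\sin(\pi\rho_1)\sin(\pi\rho_2)}{\pi\sin(\pi\rho_0)},
\end{equation}
where $\rho_0$ is the probability that a rung is occupied and $\rho_1,\rho_2$ are the probabilities for the other two directions \cite{CF17}. For the square lattice it is computed in \cite{CFT19}.

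\begin{maintheorem}[The exact error for the Gamma channel]
\label{thm:B}
Let $\eta$ be sampled from a liquid Gibbs measure, and observe the rungs through the Gamma channel with parameter $\alpha>0$. Then
\[
\sup_{x,y}\mmse(h_x-h_y\mid Y)=\lim_{|x-y|\to\infty}\mmse(h_x-h_y\mid Y)=2\alpha V.
\]
\end{maintheorem}

\begin{maintheorem}[General channels in the plane]
\label{thm:C}
Let $\eta$ be sampled from a liquid Gibbs measure, and observe the rungs through a channel with $Q_0\neq Q_1$. Then the following statements hold.
\begin{enumerate}
\item For all faces $x,y$ we have $\mmse(h_x-h_y\mid Y)\le2V(1/I_-+1)$.
\item If $I_+<1$, then $\liminf_{|x-y|\to\infty}\mmse(h_x-h_y\mid Y)\ge2V(1/I_+-1)$.
\item Let $\phi_n$ be finitely supported functions on the faces with $\sum_x\phi_n(x)=0$, $\sup_n\|\phi_n\|_{\ell^1}<\infty$ and $\|\phi_n\|_{\ell^\infty}\to0$. Then
\[
\lim_{n\to\infty}\mmse\Big(\sum_x\phi_n(x)h_x\,\Big|\,Y\Big)=0.
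\]
\end{enumerate}
\end{maintheorem}

\begin{remark}
Part 3 applies to the smeared heights that converge to the GFF, so the observations determine the scaling limit. For Gaussian noise of variance $s$, parts 1 and 2 place the large distance error between $2V(s-\frac32)$ and $2V(s+\frac54)$. Thus both the order $1/I_-$ and the leading constant in part 1 are sharp.
\end{remark}

\begin{remark}
Parts 1 and 3 remain true if further edges are observed, but we prove the lower bound only for observations of the rungs. We expect the conditional correlations to decay exponentially. This is not proved here.
\end{remark}

\subsection{Strategy of the proofs, novelties and structure of the article}
A comparison of channels, recalled in Appendix \ref{app:channels}, reduces everything to the Gamma channel. For this channel the conditional law of $\eta$ is the dimer measure with weight $Y_e$ on each rung $e$.

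In Section \ref{sec:sumrule} we prove a sum rule for the error. The conditional variance of $h_x$ is half the expected number of double-dimer loops around $x$. Since the loops have independent signs, this number is a covariance between the height and the \emph{signed} number of all loops. The signed number is a sum of turning numbers, and hence a local bilinear function of the two matchings. Integrating by parts in the Gamma variables turns the error into a sum of covariances of $h_x$ with local observables $v_e$.

In Section \ref{sec:finite} we evaluate this sum. The observable $v_e$ records whether a neighbouring dimer can jump to the rung $e$, and the jumps cancel in pairs unless they pass over $x$ or meet the boundary. All boundary terms have a favourable sign. This proves Theorem \ref{thm:A}.

In Section \ref{sec:plane} we show that the boundary terms vanish for large boxes, by comparing them with the increments of a martingale. We then show that revealing a distant boundary gives no additional information. This proves Theorems \ref{thm:B} and \ref{thm:C}.

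The main novelties are the following.
\begin{itemize}
\item The bounds hold for arbitrarily weak observations, in a marginal situation where pinning only occurs at an exponentially large scale; see Remark \ref{rem:scale}. No multiscale expansion is needed.
\item Theorem \ref{thm:A} is uniform over all regions and needs no information about limit shapes.
\item Theorem \ref{thm:B} gives a closed formula for the error, which we have not found in the literature for any rough height model on $\LL$ other than a Gaussian one.
\end{itemize}

\subsection{Earlier results}
The closest rigorous work is that of Garban and Sep\'ulveda \cite{GS24}. They observe the lattice GFF modulo $2\pi/T$, and show that it can be recovered with bounded error for small $T$, by a Peierls argument, but not for large $T$. In the continuum, Aru and Junnila \cite{AJ21} recover the GFF from its imaginary chaos. Related problems are group synchronization on grids \cite{AMMSS18} and sparse reconstruction in spin systems \cite{GP24}. We are not aware of an earlier reconstruction theorem for tilings with weak observations.

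In physics, the relevance criterion for weak measurements of critical states goes back to Garratt, Weinstein and Altman \cite{GWA23}. The renormalization group analysis of measured height fields is due to Barratt et al.\ \cite{Ba22} and to Nahum and Jacobsen \cite{NJ25}.

Several ingredients of our proof are known. The jumps are the tower moves of Luby, Randall and Sinclair \cite{LRS01}, who also found the monotonicity of the volume drift that reappears in \eqref{eq:drift}. They define the growth processes of Borodin and Ferrari \cite{BF14} and Toninelli \cite{To17}, and Chhita and Ferrari \cite{CF17} related the speed to the weight of a pair of monomers. The bilinear form in Lemma \ref{lem:turning} is modelled on the intersection pairing of Goncharov and Kenyon \cite{GK13}. Our choice of channel was suggested by the solvability of polymers and dimers with independent Gamma weights \cite{CSS15,OO15,DVP25}. In our setting the weights are not independent, because their law is biased by the partition function. The comparison of channels is the $\chi^2$ form of the less noisy order, due to Makur and Polyanskiy \cite{MP18}. The removal of the boundary in Section \ref{sec:removal} is a variant of Montanari's pinning argument \cite{Mo08}.

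\subsection{Notation}
For a finite graph $G$ we write $\Omega(G)$ for its set of perfect matchings and $Z(G):=|\Omega(G)|$. The graph $G-A$ is obtained by deleting the vertices in $A$. The symbol $\E$ refers to the joint law of $\eta$ and $Y$. Expectation under a weighted dimer measure is denoted by $\av{\cdot}$, and $\av{F;F'}:=\av{FF'}-\av F\av{F'}$. We also use the notation $\mmse(F\mid\Gcal)$ for a $\sigma$-algebra $\Gcal$. Constants $c,K$ may change from line to line. They may depend on the Gibbs measure but not on $\alpha$, unless stated otherwise.

\section{The sum rule}
\label{sec:sumrule}
We begin by drawing both lattices in the same way. Let $\T$ be a graph on $\Z^2$ in which $(i,k)$ is white for even $i$ and black for odd $i$. It contains all horizontal nearest neighbour edges, and we call the horizontal lines \emph{threads}. Its remaining edges, the rungs, are given for $j,k\in\Z$ by
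\begin{align*}
&(2j,k)\sim(2j+1,k+1)&&\text{in the honeycomb case},\\
&(6j,k)\sim(6j-1,k+1)\quad\text{and}\quad(6j+2,k)\sim(6j+3,k+1)&&\text{in the square case}.
\end{align*}
In the first case $\T$ is the honeycomb lattice. In the second case $\T$ is obtained from the square lattice by \emph{splitting} every vertex $u$ into a path $u_{NW},u_*,u_{SE}$, where $u_{NW}$ keeps the north and west edges of $u$, and $u_{SE}$ keeps the south and east edges. Splitting a vertex gives a bijection of perfect matchings that preserves the states of the old edges and the heights of the faces. It maps regions to regions. From now on we therefore work on $\T$.

The part of the plane between two consecutive threads is called a \emph{strip}. Its rungs are ordered from left to right. We will use two properties of $\T$.
\begin{itemize}
\item[(T1)] Every rung joins a white vertex to a black vertex on the thread above. No two rungs share a vertex.
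\item[(T2)] Every face lies between two consecutive rungs of a strip, and exactly two other rungs have an endpoint on its boundary.
\end{itemize}

Let $L(u)$ and $R(u)$ be the indicators that the vertex $u$ is matched to its left and to its right neighbour on the thread. For a rung $e=\ww\bb$ with $\ww$ white and $\bb$ black, put
\begin{equation}
\label{eq:v}
v_e:=L(\ww)-R(\bb)=L(\bb)-R(\ww).
\end{equation}
Thus $v_e=1$ if both endpoints are matched to the left, $v_e=-1$ if both are matched to the right, and $v_e=0$ otherwise. In particular,
\begin{equation}
\label{eq:exclusion}
\eta_ev_e=0.
\end{equation}

Let $G$ be a region of $\T$, let $\eta$ be uniform on $\Omega(G)$, and observe the rungs of $G$ through the Gamma channel. The likelihood ratio of this channel is $Y_e/\alpha$. The number of occupied rungs is the same for all $\eta\in\Omega(G)$, since in each strip it is determined by the colours of the vertices below. Hence the conditional law of $\eta$ given $Y$ is
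\begin{equation}
\label{eq:posterior}
\av{F}=\frac1{Z_Y}\sum_{\eta\in\Omega(G)}W(\eta)F(\eta),\qquad W(\eta):=\prod_{e\text{ rung}}Y_e^{\eta_e},
\end{equation}
where $Z_Y$ is the normalization. The main result of this section is the following.

\begin{theorem}[Sum rule]
\label{thm:sumrule}
In the setting above we have, for every face $x$,
\[
\mmse(h_x\mid Y)=\sum_{e}\E\big[(Y_e-\alpha)\av{h_x;v_e}\big],
\]
where the sum runs over the rungs of $G$.
\end{theorem}

The proof needs two lemmas. The superposition of two perfect matchings $\eta,\eta'$ consists of doubled edges and disjoint loops. The \emph{sign} of a loop is the jump of $h(\eta)-h(\eta')$ from its outside to its inside. We let $\Ncal(\eta,\eta')$ be the sum of the signs of all loops.

\begin{lemma}
\label{lem:loops}
Consider any finite plane bipartite graph with positive edge weights, with heights defined by \eqref{eq:height} and equal to zero on the unbounded face. Let $\eta,\eta'$ be independent samples of its dimer measure. Given the loops, their signs are independent and uniform on $\{-1,1\}$. Moreover $2\av{h_x;h_y}$ is the expected number of loops that enclose both $x$ and $y$. In particular $\av{h_x;h_y}\ge0$.
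\end{lemma}

\begin{lemma}
\label{lem:turning}
For all $\eta,\eta'\in\Omega(G)$ we have
\[
\Ncal(\eta,\eta')=-\sum_{e}\eta_e\,v_e(\eta').
\]
\end{lemma}

Two further facts about $v_e$ will be needed in the later sections. For rungs $e<f$ of one strip, let $C(e,f)$ be the cycle that bounds the faces between them. It has two perfect matchings. We say that it is \emph{high} in $\eta$ if $\eta$ contains the one that uses $e$, and \emph{low} if $\eta$ contains the one that uses $f$. In either case we write $\eta^C$ for the matching obtained by switching along $C=C(e,f)$. Switching from high to low makes a dimer jump from $e$ to $f$. It lowers the height by one on the faces enclosed by $C$.

\begin{lemma}
\label{lem:v}
\begin{enumerate}
\item Let $y_1,y_2$ be the faces to the left and to the right of the rung $e=\ww\bb$. Let $y_3$ be the face below $\ww$ and $y_4$ the face above $\bb$. Then
\[
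v_e(\eta)-v_e(\eta^0)=h_{y_1}+h_{y_2}-h_{y_3}-h_{y_4}.
\]
\item Let $e<f$ be consecutive rungs, and let $\eta$ be a matching that covers all vertices of the face between them. Suppose that $v_f=1$. Then the vertices of this face that are not on $e$ are matched with each other along the threads, and either $\eta_e=1$ or $v_e=1$. The same holds with left and right exchanged and $v$ replaced by $-v$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{thm:sumrule}}
Fix $Y$ and let $\eta,\eta'$ be independent samples of \eqref{eq:posterior}. The difference $h_x(\eta)-h_x(\eta')$ is the sum of the signs of the loops around $x$. By Lemma \ref{lem:loops}, the expectation of
\[
\big(h_x(\eta)-h_x(\eta')\big)\,\Ncal(\eta,\eta')
\]
is the expected number of these loops, which is $2\av{h_x;h_x}$. Exchanging $\eta$ and $\eta'$ changes the sign of $\Ncal$. Hence $h_x(\eta)\Ncal(\eta,\eta')$ has expectation $\av{h_x;h_x}$, and $\Ncal$ has expectation zero. By Lemma \ref{lem:turning} this says that
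\begin{equation}
\label{eq:two}
\av{h_x;h_x}=-\sum_e\av{h_x\eta_e}\av{v_e}\qquad\text{and}\qquad\sum_e\av{\eta_e}\av{v_e}=0.
\end{equation}

From now on $\eta$ denotes the hidden matching. Given $\eta$, the variable $Y_e$ has density proportional to $y^{\alpha+\eta_e-1}e^{-y}$. If $g$ is a smooth function of $Y$ such that $g$ and $Y_e\partial_{Y_e}g$ are bounded, then integration by parts gives
\[
\E\big[(Y_e-\alpha-\eta_e)\,g\mid\eta\big]=\E\big[Y_e\partial_{Y_e}g\mid\eta\big].
\]
We take $g=\av{v_e}$. By \eqref{eq:exclusion},
\[
Y_e\partial_{Y_e}\av{v_e}=\av{v_e;\eta_e}=-\av{\eta_e}\av{v_e},
\]
and these terms sum to zero by \eqref{eq:two}. Multiplying by $h_x(\eta)$ and taking expectations, we get
\[
\sum_e\E\big[h_x\,\eta_e\av{v_e}\big]=\sum_e\E\big[h_x\,(Y_e-\alpha)\av{v_e}\big].
\]
We condition on $Y$ on both sides and use the first identity in \eqref{eq:two}. This yields
\begin{equation}
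\label{eq:almost}
\mmse(h_x\mid Y)=-\sum_e\E\big[(Y_e-\alpha)\av{h_x}\av{v_e}\big].
\end{equation}
Finally, conditioning on $\eta$ gives
\[
\E\big[(Y_e-\alpha)\av{h_xv_e}\big]=\E\big[(Y_e-\alpha)h_xv_e\big]=\E[\eta_eh_xv_e]=0.
\]
Adding these vanishing terms to \eqref{eq:almost} proves the theorem.\qed

\subsection{Proofs of Lemmas \ref{lem:loops}, \ref{lem:turning} and \ref{lem:v}}

\begin{proof}[Proof of Lemma \ref{lem:loops}]
Exchanging $\eta$ and $\eta'$ along one loop preserves the product of their weights and reverses the sign of that loop only. This proves the first claim. The second follows because $2\av{h_x;h_y}$ is the expectation of $(h_x(\eta)-h_x(\eta'))(h_y(\eta)-h_y(\eta'))$, and each factor is a sum of signs.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:turning}]
Orient the edges of $\eta$ from white to black and those of $\eta'$ from black to white. This orients every loop. By \eqref{eq:height}, the larger value of $h(\eta)-h(\eta')$ is on the right of the loop. The sign of a loop is therefore $+1$ if it runs clockwise and $-1$ otherwise. In other words, the sign is minus the turning number.

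We compute the turning number as the signed number of times the direction of the loop traverses the upper half of the unit circle. On the threads the direction is horizontal. By (T1), the loop runs up the rungs of $\eta$ and down the rungs of $\eta'$, and every rung is preceded and followed by a thread edge. So only the rungs $e$ of the loop with $\eta_e=1$ can contribute.

If $v_e(\eta')=1$, the loop arrives moving right and leaves moving left, which contributes $+1$. If $v_e(\eta')=-1$, it arrives moving left and leaves moving right, which contributes $-1$. If $v_e(\eta')=0$, it leaves in the direction in which it arrived, which contributes $0$. The turning number is thus the sum of $\eta_ev_e(\eta')$ over the rungs of the loop. Doubled rungs contribute nothing to the sum in the lemma, by \eqref{eq:exclusion}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:v}]
The step from $y_3$ to $y_1$ crosses the left thread edge of $\ww$. The step from $y_2$ to $y_4$ crosses the right thread edge of $\bb$. In both cases the white endpoint is on the right, so part 1 follows from \eqref{eq:height} and \eqref{eq:v}.

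For part 2, follow the lower side of the face from right to left. The white endpoint of $f$ is matched to the left, so the next white vertex cannot be matched to the right. If that vertex is not on $e$, then it has no rung, and it is matched to the left as well. Continuing in this way, we find that the white endpoint of $e$ is not matched to the right. The same argument applies to the black vertices on the upper side. Hence either $e$ is occupied or both its endpoints are matched to the left.
\end{proof}

\section{Analysis of finite regions}
\label{sec:finite}
Let $G$ be a region of $\T$. A \emph{segment} is a maximal sequence $e_0<\dots<e_n$ of consecutive rungs of a strip, all in $G$, such that the faces between them are interior. Every rung of $G$ lies in exactly one segment.

A \emph{move} is a pair $(\eta,f)$, where $\eta\in\Omega(G)$ and $f$ is a rung of $G$ with $v_f(\eta)\ne0$. Suppose that $v_f(\eta)=1$. Applying part 2 of Lemma \ref{lem:v} repeatedly, we find two possibilities.
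\begin{itemize}
\item The segment contains an occupied rung to the left of $f$. If $e$ is the nearest one, then $C(e,f)$ is high. We call the move \emph{inner}, and say that it \emph{sweeps} the faces between $e$ and $f$.
\item There is no such rung. Then $v_{e_0}=1$, so the left neighbours $u,u'$ of the endpoints of $e_0$ belong to $G$. The path that runs from $u$ along its thread, across $f$, and back along the other thread to $u'$ alternates between occupied and empty edges. We say that the move \emph{enters from the left} and sweeps the faces between $e_0$ and $f$.
\end{itemize}
Moves with $v_f(\eta)=-1$ are classified in the same way, with left and right exchanged.

For an interior face $x$, let $M_x$ be the set of moves that sweep $x$, leaving out the inner moves with $v_f=-1$. Let $\epsilon_x$ consist of a black vertex on the lower side of $x$ and a white vertex on its upper side. These are not endpoints of the two rungs that bound $x$.

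\begin{proposition}
\label{prop:finite}
If the rungs of $G$ are observed through the Gamma channel, then for every interior face $x$,
\[
\mmse(h_x\mid Y)\le\alpha\,\frac{|M_x|}{Z(G)}\le\alpha\,\frac{Z(G-\epsilon_x)}{Z(G)}.
\]
\end{proposition}

The last ratio can be large, but not for all choices of the rungs at once.

\begin{lemma}
\label{lem:kuo}
Let $x$ be an interior face of a region of $\LL$. After a suitable rotation of $\LL$ about the centre of $x$, and possibly an exchange of the colours, the corresponding region $G$ of $\T$ satisfies $Z(G-\epsilon_x)\le\kappa Z(G)$. Here $\kappa$ is as in Theorem \ref{thm:A}.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $x$ is interior. Choose the rungs as in Lemma \ref{lem:kuo}; this changes $h_x$ at most by a sign. Discard the observations of all other edges, which can only increase the error. Put $\alpha=1+1/I_-$. By Lemma \ref{lem:examples}, the Fisher information of the Gamma channel is at most $1/(\alpha-1)=I_-$ at every $t$. By Lemma \ref{lem:compare}, replacing $Q$ by this channel can only increase the error. Proposition \ref{prop:finite} now gives the bound $\kappa\alpha$. For revealed tiles we use $1+1/I_-\le2/p$.
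\end{proof}

\subsection{Proof of Proposition \ref{prop:finite}}
We split the sum in Theorem \ref{thm:sumrule} into the part proportional to $\alpha$ and the part proportional to $Y_e$.

Sum part 1 of Lemma \ref{lem:v} over the rungs of $G$. An interior face appears twice with a plus sign, since both its rungs are in $G$. By (T2) it appears at most twice with a minus sign. Hence $\sum_ev_e$ is a constant plus a linear combination of heights with non-negative coefficients. By Lemma \ref{lem:loops},
\begin{equation}
\label{eq:drift}
\sum_e\av{h_x;v_e}\ge0.
\end{equation}

Next we claim that for all positive weights $Y$,
\begin{equation}
\label{eq:flux}
\sum_fY_f\av{h_x;v_f}\le\frac1{Z_Y}\sum_{(\eta,f)\in M_x}Y_fW(\eta).
\end{equation}
Put $g:=h_x-\av{h_x}$. The left-hand side of \eqref{eq:flux}, multiplied by $Z_Y$, equals
\begin{equation}
\label{eq:moves}
\sum_{\text{moves }(\eta,f)}Y_fW(\eta)\,v_f(\eta)\,g(\eta).
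\end{equation}
We treat the three types of moves separately.

\emph{Inner moves.} An inner move $(\eta,f)$ with $v_f=1$ and cycle $C=C(e,f)$ is paired with the inner move $(\eta^C,e)$, which has $v_e=-1$. We have $Y_fW(\eta)=Y_eW(\eta^C)$. Also $g(\eta)-g(\eta^C)$ is $1$ if the move sweeps $x$ and $0$ otherwise. So the inner moves contribute to \eqref{eq:moves} exactly the sum of $Y_fW(\eta)$ over the inner moves in $M_x$.

\emph{Moves entering from the left.} Fix a segment $e_0<\dots<e_n$ for which $u,u'\in G$. The face of $\T$ to the left of $e_0$ is not interior, so it lies in the unbounded face of $G$. Draw a new edge $uu'$ of weight $1$ through it. The enlarged graph is plane and bipartite, and it has one new bounded face $y$, adjacent to $e_0$. Its perfect matchings are those of $G$, together with the set $\Omega'$ of matchings that use the new edge. We extend $h$, $g$ and $W$ to $\Omega'$. The upper endpoint of the new edge is white, so $h_y=0$ on $\Omega(G)$ and $h_y=-1$ on $\Omega'$. Lemma \ref{lem:loops} for the enlarged graph gives $\av{h_x;h_y}\ge0$ there. This means that
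\begin{equation}
\label{eq:monotone}
\sum_{\zeta\in\Omega'}W(\zeta)g(\zeta)\le0.
\end{equation}

Given a move $(\eta,f)$ entering this segment from the left, switch along the cycle formed by its path and the new edge. We obtain $\zeta\in\Omega'$ with
\[
W(\zeta)=Y_fW(\eta),\qquad g(\eta)=g(\zeta)+\1\{(\eta,f)\text{ sweeps }x\}.
\]
This map is a bijection onto $\Omega'$. Indeed, let $\zeta\in\Omega'$. The height increases from $-1$ to $0$ along the segment, so $\zeta$ occupies one more of its rungs than $\eta^0$ does. In particular it occupies at least one; let $f$ be the leftmost. The endpoints of $e_0$ are not matched to the left, so either $f=e_0$ or $v_{e_0}(\zeta)=-1$. By part 2 of Lemma \ref{lem:v}, the cycle through the new edge and $f$ is alternating. Switching along it gives the unique preimage of $\zeta$.

By \eqref{eq:monotone}, the moves entering this segment from the left therefore contribute to \eqref{eq:moves} at most the sum of $Y_fW(\eta)$ over those that sweep $x$.

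\emph{Moves entering from the right.} The construction is the mirror image. The new face now has height $+1$ on $\Omega'$, so the inequality \eqref{eq:monotone} is reversed. We have $v_f=-1$ and $g(\eta)=g(\zeta)-\1\{(\eta,f)\text{ sweeps }x\}$. The conclusion is the same as before, and \eqref{eq:flux} follows.

Now take expectations. The right-hand side of \eqref{eq:flux} is the conditional expectation given $Y$ of $\sum_fY_f\1\{(\eta,f)\in M_x\}$. Every move has $\eta_f=0$, and in that case $\E[Y_f\mid\eta]=\alpha$. So its expectation is $\alpha|M_x|/Z(G)$. Together with Theorem \ref{thm:sumrule} and \eqref{eq:drift}, this proves the first inequality.

For the second inequality, take $(\eta,f)\in M_x$ and delete $\epsilon_x$ from the cycle or path of the move. What remains is a union of paths, each with an even number of vertices. Match these paths perfectly and keep $\eta$ elsewhere. The result is a perfect matching of $G-\epsilon_x$. Its nearest occupied rungs to the left and to the right of $x$ in the segment, or the absence of such a rung on one side, determine the type of the move and its cycle or path. Hence the map is injective, and $|M_x|\le Z(G-\epsilon_x)$.\qed

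\subsection{Proof of Lemma \ref{lem:kuo}}
We use the following identity of Kuo \cite{Ku04}. Let $H$ be a plane bipartite graph with equally many black and white vertices. Let $p,q,r,s$ lie in this cyclic order on a face, with $p,q$ of one colour and $r,s$ of the other. Write $Z:=Z(H)$, $Z_{pr}:=Z(H-\{p,r\})$, and so on. Then
\begin{equation}
\label{eq:kuo}
Z_{pr}Z_{qs}=Z_{ps}Z_{qr}-Z\,Z_{pqrs}.
\end{equation}

On the honeycomb lattice, label the vertices of $x$ cyclically by $1,\dots,6$. The set $\epsilon_x$ is a pair of opposite vertices, and by a rotation it can be made equal to $\{1,4\}$ or to $\{2,5\}$. Apply \eqref{eq:kuo} with $(p,q,r,s)=(5,1,2,4)$. If $e$ and $e'$ are the edges $12$ and $45$, we get
\[
\frac{Z_{25}}Z\cdot\frac{Z_{14}}Z=\E[\eta_e]\E[\eta_{e'}]-\E[\eta_e\eta_{e'}]\le\frac14.
\]
So one of the two ratios is at most $1/2$.

On the square lattice, let $x$ have the corners $a=(0,0)$, $b=(1,0)$, $c=(1,1)$ and $d=(0,1)$. We may assume that $a$ is white. Let $H$ be the region with only two vertices split: $a$ into $a_{NW},a_*,a_{SE}$, and $b$ into $b_{SW},b_*,b_{NE}$. For the standard choice of rungs we may take $\epsilon_x=\{a_*,c_{NW}\}$. Deleting $c_{NW}$ forces the edge $c_*c_{SE}$, and the other splittings do not affect the count. Hence $Z(G-\epsilon_x)=Z_{a_*c}$. After a quarter turn and an exchange of the colours, we obtain $Z_{b_*d}$ in the same way.

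The vertices $d,a_*,b_*,c$ lie in this order on the face $x$ of $H$. The first two are black and the last two are white. By \eqref{eq:kuo},
\[
Z_{b_*d}\,Z_{a_*c}\le Z_{cd}\,Z_{a_*b_*}.
\]
We have $Z_{cd}\le Z$ because $cd$ is an edge. In a perfect matching of $H-\{a_*,b_*\}$, the vertices $a_{SE}$ and $b_{SW}$ are matched either to each other, or to $(0,-1)$ and $(1,-1)$. Delete $a_{SE}$ and $b_{SW}$, and in the second case match $(0,-1)$ with $(1,-1)$. Renaming $a_{NW},b_{NE}$ as $a,b$ gives a perfect matching of the original region. This map is at most two-to-one, so $Z_{a_*b_*}\le2Z$. Hence one of $Z_{a_*c}/Z$ and $Z_{b_*d}/Z$ is at most $\sqrt2$.\qed

\section{The Gibbs measures and the exact error}
\label{sec:plane}
In this section $\eta$ is sampled from a liquid Gibbs measure, viewed on $\T$. Translations are those that preserve $\T$ and its colouring. Unless stated otherwise, $Y$ is the output of the Gamma channel with parameter $\alpha$ on all rungs.

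We use the word \emph{cycle} only for the cycles $C=C(e,f)$. The \emph{size} of $C$ is the number of faces it encloses, and we write $x\in C$ if $x$ is one of them. By the Gibbs property, $C$ is high and low with the same probability $q(C)$. Let $q_\ell$ be the largest value of $q(C)$ among the cycles of size $\ell$. A high cycle of size $\ell$ has $\ell$ consecutive empty rungs. By Lemma \ref{lem:gap}, $q_\ell$ therefore decays faster than any power of $\ell$. The same lemma shows that almost surely every strip has infinitely many occupied rungs in both directions. Part 2 of Lemma \ref{lem:v} then gives
\begin{equation}
\label{eq:vcycles}
v_f=\sum_{e<f}\1\{C(e,f)\text{ is high}\}-\sum_{e>f}\1\{C(f,e)\text{ is low}\}.
\end{equation}

We define
\begin{equation}
\label{eq:V}
V:=\sum_{C\ni x}q(C).
\end{equation}
This is the expected number of possible jumps across $x$ in one direction. It is finite, and it is positive because a face can be flipped with positive probability. It does not depend on $x$. Indeed, by \eqref{eq:vcycles} its values on the two sides of a rung $f$ differ by $\E[v_f]$. One of the two expressions in \eqref{eq:v} is the difference between the states of two thread edges that are vertical translates of each other, so $\E[v_f]=0$.

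Let $U_r:=[-r,r]^2\cap\Z^2$, and let $\Fcal_r$ be generated by the edges that have an endpoint outside $U_r$. Put
\[
\Gcal_r:=\sigma(Y)\vee\Fcal_r,\qquad\Gcal_\infty:=\bigcap_r\Gcal_r.
\]
The vertices of $U_r$ that are not matched to the outside form a region $G_r$. Given $\Fcal_r$, the matching inside is uniform on $\Omega(G_r)$. Given $\Gcal_r$, it has the law \eqref{eq:posterior}. For a face $x$, define
\[
\delta_x^r:=h_x-h_z-\E[h_x-h_z\mid\Gcal_r],\qquad m_r(x):=\E\big[(\delta_x^r)^2\big],
\]
where $z$ is any face with a vertex outside $U_r$. The choice of $z$ does not matter. In the notation \eqref{eq:posterior} for $G_r$, we have $\delta_x^r=h_x-\av{h_x}$. Since the $\sigma$-algebras $\Gcal_r$ decrease,
\begin{equation}
\label{eq:pythagoras}
\E\big[(\delta_x^{r'}-\delta_x^r)^2\big]=m_{r'}(x)-m_r(x)\qquad\text{for }r\le r'.
\end{equation}

The theorems follow from two propositions.

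\begin{proposition}
\label{prop:exact}
For every face $x$, the sequence $m_r(x)$ increases to $\alpha V$ as $r\to\infty$.
\end{proposition}

\begin{proposition}
\label{prop:removal}
Let $\beta>\alpha$, and let $\Gcal_\infty^\beta$ be defined as $\Gcal_\infty$, but with the Gamma channel of parameter $\beta$. Then for every square integrable function $F$ of $\eta$,
\[
\mmse(F\mid Y)\le\mmse(F\mid\Gcal_\infty^\beta).
\]
\end{proposition}

\subsection{Proofs of Theorems \ref{thm:B} and \ref{thm:C}}
By \eqref{eq:pythagoras} and Proposition \ref{prop:exact}, $\delta_x^r$ converges in $L^2$ to a limit $\delta_x$ with $\E[\delta_x^2]=\alpha V$. Let $\phi$ be finitely supported with $\sum_x\phi(x)=0$. Backward martingale convergence gives
\begin{equation}
\label{eq:linear}
\mmse\Big(\sum_x\phi(x)h_x\,\Big|\,\Gcal_\infty\Big)=\sum_{x,y}\phi(x)\phi(y)\,\E[\delta_x\delta_y].
\end{equation}
We claim that
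\begin{equation}
\label{eq:cov}
0\le\E[\delta_x\delta_y]\le\alpha V,\qquad\lim_{|x-y|\to\infty}\E[\delta_x\delta_y]=0.
\end{equation}
The bounds follow from Lemma \ref{lem:loops} in $G_r$ and from the Cauchy--Schwarz inequality.

For the limit, let $U$ and $U'$ be translates of $U_r$ centred within a bounded distance of $x$ and $y$. Define $\delta_x^U$ and $\delta_y^{U'}$ with these boxes in place of $U_r$. The identity \eqref{eq:pythagoras} holds for any two nested boxes. By translation invariance, $\delta^U_x$ and $\delta_y^{U'}$ therefore approximate $\delta_x$ and $\delta_y$ in $L^2$ as $r\to\infty$, uniformly in $x$ and $y$. If the boxes are disjoint, then $\delta_y^{U'}$ is a function of $Y$ and of the edges with an endpoint outside $U$. It is then orthogonal to $\delta_x^U$. This proves \eqref{eq:cov}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Since $\sigma(Y)\subset\Gcal_\infty$, equations \eqref{eq:linear} and \eqref{eq:cov} give
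\[
\mmse(h_x-h_y\mid Y)\ge2\alpha V-2\E[\delta_x\delta_y],
\]
and the right-hand side tends to $2\alpha V$ as $|x-y|\to\infty$. Conversely, Proposition \ref{prop:removal}, together with \eqref{eq:linear} and \eqref{eq:cov} for the parameter $\beta$, gives $\mmse(h_x-h_y\mid Y)\le2\beta V$ for every $\beta>\alpha$. Let $\beta\downarrow\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Lemmas \ref{lem:compare} and \ref{lem:examples}, the error for $Q$ is at most the error for the Gamma channel with $\alpha=1/I_-+1$. If $I_+<1$, it is at least the error for the Gamma channel with $\alpha=1/I_+-1$. Parts 1 and 2 thus follow from Theorem \ref{thm:B}.

For part 3, take $\beta>1/I_-+1$. By the same comparison and Proposition \ref{prop:removal}, the error is at most the right-hand side of \eqref{eq:linear} for the parameter $\beta$. For every $D\geq1$ this is at most
\[
K\beta D^2\|\phi_n\|_{\ell^\infty}\|\phi_n\|_{\ell^1}+\|\phi_n\|_{\ell^1}^2\sup_{|x-y|>D}\E[\delta_x\delta_y].
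\]
Let $n\to\infty$ and then $D\to\infty$, and use \eqref{eq:cov}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exact}}
Fix $x$ and drop it from the notation. Let $r_0$ be such that all vertices of $x$ lie in $U_{r_0}$, and let $r\ge r_0$.

\emph{Step 1: a uniform bound.} Apply Proposition \ref{prop:finite} to $G_r$, conditionally on $\Fcal_r$. By \eqref{eq:vcycles}, each move of $G_r$ that sweeps $x$ corresponds to a high or a low cycle of $\T$ that encloses $x$, and different moves from the same matching give different cycles. Hence $m_r\le2\alpha V$. In particular $m_r$ increases to a limit $m_\infty\le2\alpha V$.

\emph{Step 2: the sum rule in terms of cycles.} Theorem \ref{thm:sumrule}, applied conditionally on $\Fcal_r$, gives
\[
m_r=\E\Big[\sum_{f\in G_r}(Y_f-\alpha)v_f\,\delta^r\Big].
\]
The restriction to $f\in G_r$ can be dropped. Indeed, on the $\Fcal_r$-measurable event $\{f\notin G_r\}$ the variable $\delta^r$ does not depend on $Y_f$. Averaging over $Y_f$ then produces the factor $\eta_fv_f=0$.

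If $f$ has no endpoint in $U_r$, then $Y_f$ and $v_f$ are $\Gcal_r$-measurable, so that $\E[v_f\delta^r]=\E[Y_fv_f\delta^r]=0$. Consider the sum of $v_f$ over the remaining rungs. By part 1 of Lemma \ref{lem:v} and (T2), the height of each face with all its vertices in $U_r$ has coefficient zero in this sum. So the sum is $\Fcal_r$-measurable and hence orthogonal to $\delta^r$. We conclude that $m_r=\sum_f\E[Y_fv_f\delta^r]$.

For $C=C(e,f)$, put
\[
s_C:=Y_f\1\{C\text{ is high}\}-Y_e\1\{C\text{ is low}\}.
\]
Inserting \eqref{eq:vcycles} and regrouping, we obtain
\begin{equation}
\label{eq:cycles}
m_r=\sum_{C\text{ meets }U_r}\E[s_C\,\delta^r].
\end{equation}
Here we used that, for a cycle with no vertex in $U_r$, both terms of $s_C$ are $\Gcal_r$-measurable. The remaining series converges absolutely, because $\delta^r$ is bounded and $q_\ell$ decays rapidly.

\emph{Step 3: reversibility.} Condition on $Y$ and on the edges off $C=C(e,f)$, and suppose that $C$ is high or low. The odds of these two states are $Y_e:Y_f$. Therefore, for every function $F$ for which the expectations exist,
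\begin{equation}
\label{eq:reversible}
\E[s_CF]=\E\big[Y_f\1\{C\text{ is high}\}\big(F(\eta,Y)-F(\eta^C,Y)\big)\big].
\end{equation}
This has two consequences. First, $\E[s_Cs_{C'}]=0$ if $C$ and $C'$ have no common edge. Second, if all vertices of $C$ lie in $U_{r'}$, then switching $C$ from high to low lowers $\delta^{r'}$ by $\1\{x\in C\}$. Since $\eta_f=0$ when $C$ is high, this gives
\begin{equation}
\label{eq:bulk}
\E[s_C\,\delta^{r'}]=\alpha\,q(C)\,\1\{x\in C\}.
\end{equation}

\emph{Step 4: the boundary term.} Let $S_{r,\ell}$ be the sum of $s_C$ over the cycles of size $\ell$ that have vertices both inside and outside $U_r$. These cycles lie in $U_{r+8\ell}$. We use \eqref{eq:bulk} with $r'=r+8\ell$ for them, and with $r'=r$ for the cycles inside $U_r$. Every cycle that encloses $x$ meets $U_r$, so \eqref{eq:cycles} becomes
\begin{equation}
\label{eq:boundary}
\alpha V-m_r=\sum_{\ell\ge1}\E\big[S_{r,\ell}\,(\delta^{r+8\ell}-\delta^r)\big].
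\end{equation}
The sum $S_{r,\ell}$ has at most $Kr\ell$ terms, and each of its cycles shares an edge with at most $K\ell$ of the others. Also $\E[s_C^2]\le2\alpha(\alpha+1)q_\ell$. By Step 3,
\[
\E[S_{r,\ell}^2]\le K(1+\alpha)^2\,r\,\ell^2q_\ell.
\]
We apply the Cauchy--Schwarz inequality to each expectation in \eqref{eq:boundary} and then to the sum over $\ell$. With \eqref{eq:pythagoras} this gives
\[
(\alpha V-m_r)^2\le K(1+\alpha)^2\,r\sum_{\ell\geq1}\ell\sqrt{q_\ell}\,(m_{r+8\ell}-m_r).
\]
Now $\sum_{r\ge r_0}(m_{r+8\ell}-m_r)\le8\ell\,m_\infty$, and $\sum_\ell\ell^2\sqrt{q_\ell}<\infty$. Hence
\begin{equation}
\label{eq:summable}
\sum_{r\ge r_0}\frac{(\alpha V-m_r)^2}{r}\le K(1+\alpha)^2m_\infty<\infty.
\end{equation}
Since $m_r\to m_\infty$ and the harmonic series diverges, we must have $m_\infty=\alpha V$.\qed

\begin{remark}
\label{rem:scale}
As $m_r$ is increasing, \eqref{eq:summable} shows that $\alpha V-m_r\le K\alpha^{3/2}/\sqrt{\log r}$ for $\alpha\ge1$ and $r\ge2r_0$, for a fixed face $x$. On the other hand, $m_r\le K\log r$ holds even without observations \cite{KOS06}. So for large $\alpha$ the error reaches half of its limit when $\log r$ is of order $\alpha$. This is the exponentially large length expected in the marginal case.
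\end{remark}

\subsection{Proof of Proposition \ref{prop:removal}}
\label{sec:removal}
Almost surely the occupied rungs cut every thread into finite paths, so they determine $\eta$. The map $F\mapsto\mmse(F\mid\Gcal)^{1/2}$ is $1$-Lipschitz on $L^2$. We may therefore assume that $F$ depends only on a finite set $A$ of rungs.

Let $\Gamma_e$ be independent Gamma variables with shape $\beta-\alpha$, independent of $(\eta,Y)$. Put
\[
Y^\beta_e:=Y_e+\Gamma_e,\qquad X_e:=Y_e/Y_e^\beta.
\]
Then $Y^\beta$ is the output of the Gamma channel with parameter $\beta$. Given $\eta$, all the variables $Y_e^\beta$ and $X_e$ are independent, and $X_e$ has a Beta distribution with mean $(\alpha+\eta_e)/(\beta+\eta_e)$. This mean takes different values for $\eta_e=0$ and $\eta_e=1$. So an affine function of $X_e$ has conditional mean $\eta_e$. Writing $F$ as a multilinear polynomial, we obtain a bounded function $\hat F$ of $X_A:=(X_e)_{e\in A}$ with $\E[\hat F\mid\eta]=F$.

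For large $r$, choose $n\ge cr^2$ disjoint translates $A_1,\dots,A_n$ of $A$ inside $U_r$. Let $F_j,\hat F_j$ be the corresponding translates of $F,\hat F$. In this proof the constants may depend on $F$, $\alpha$ and $\beta$. Let $\xi$ record the states of the edges with exactly one endpoint in $U_r$. Its entropy is at most $Kr$. Put
\[
\Hcal_j:=\sigma(Y^\beta,X_{A_1},\dots,X_{A_{j-1}}).
\]
By the chain rule for mutual information, $\sum_jI(\xi;X_{A_j}\mid\Hcal_j)\le Kr$. Hence there is a $j$ with $I(\xi;X_{A_j}\mid\Hcal_j)\le K/r$.

By conditional independence, $F_j$ and $\hat F_j$ have the same conditional expectations given $\Hcal_j$, and also given $\Hcal_j$ and $\xi$. Pinsker's inequality then gives
\begin{align*}
\mmse(F_j\mid\Hcal_j)-\mmse(F_j\mid\Hcal_j,\xi)&=\E\Big[\big(\E[\hat F_j\mid\Hcal_j,\xi]-\E[\hat F_j\mid\Hcal_j]\big)^2\Big]\\
&\le2\|\hat F\|_\infty^2\,I(\xi;X_{A_j}\mid\Hcal_j)\le K/r.
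\end{align*}
We have $\Hcal_j\subset\sigma(Y,\Gamma)$, and $\Gamma$ is independent of $(\eta,Y)$. Consequently
\[
\mmse(F_j\mid Y)\le\mmse(F_j\mid\Hcal_j)\le\mmse(F_j\mid Y^\beta,\xi)+K/r.
\]
The region $G_r$ is determined by $\xi$. So the last error equals $\mmse(F_j\mid\sigma(Y^\beta)\vee\Fcal_r)$, which is at most $\mmse(F_j\mid\Gcal_\infty^\beta)$. By translation invariance we may replace $F_j$ by $F$ at both ends of this chain of inequalities. Letting $r\to\infty$ completes the proof.\qed

\appendix

\section{Comparison of channels}
\label{app:channels}
The following lemma is the binary case of the comparison in \cite{MP18}. We include the short proof.

\begin{lemma}
\label{lem:compare}
Let $(\eta_e)$ be a countable family of $\{0,1\}$-valued random variables, and let $F$ be a square integrable function of them. Let $Y$ and $Y'$ be the observations of the same subfamily through the channels $Q$ and $Q'$. If $\Ical_Q(t)\ge\Ical_{Q'}(t)$ for all $t\in(0,1)$, then $\mmse(F\mid Y)\le\mmse(F\mid Y')$.
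\end{lemma}

\begin{proof}
By martingale convergence we may assume that finitely many variables are observed. We change the channel for one variable $\eta_e$ at a time. Condition on all the other observations, and let $t$ be the conditional probability that $\eta_e=1$. If $t\in\{0,1\}$, then $Y_e$ carries no information. Otherwise write $\E[F\mid\eta_e]=a+b\eta_e$ under the conditional law. Then $\E[F\mid Y_e]=a+b\,\P(\eta_e=1\mid Y_e)$, and by Bayes' formula
\[
\P(\eta_e=1\mid Y_e)-t=t(1-t)\,\frac{dQ_1-dQ_0}{(1-t)\,dQ_0+t\,dQ_1}(Y_e).
\]
So observing $Y_e$ lowers the conditional variance of $F$ on average by $b^2t^2(1-t)^2\,\Ical_Q(t)$. This is at least the corresponding amount for $Q'$.
\end{proof}

\begin{lemma}
\label{lem:examples}
Every channel satisfies $(\int|dQ_1-dQ_0|)^2\le I_-\le4$. The three channels of Section \ref{sec:main} satisfy the bounds stated there.
\end{lemma}

\begin{proof}
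The lower bound is the Cauchy--Schwarz inequality, and the upper bound follows by taking $t=1/2$. For revealed tiles, $Q_0=\delta_0$ and $Q_1$ is the Bernoulli law with parameter $p$. Hence $\Ical_Q(t)=p/(t(1-tp))\ge p$.

In the other two examples the means of $Q_1$ and $Q_0$ differ by one. By the Cauchy--Schwarz inequality, $1/\Ical_Q(t)$ is at most the variance of $(1-t)Q_0+tQ_1$. This variance is $s+t(1-t)\le s+\frac14$ for Gaussian noise. For the Gamma channel it is $\alpha+t+t(1-t)\le\alpha+1$.

Finally, $\Ical_Q$ is convex, so $I_+$ is at most the larger of the values of the integral in \eqref{eq:fisher} at $t=0$ and $t=1$. For Gaussian noise both equal $e^{1/s}-1$, and $1/(e^{1/s}-1)\ge s-\frac12$. For the Gamma channel with $\alpha>1$ they are $1/\alpha$ and $1/(\alpha-1)$.
\end{proof}

\section{Gap probabilities of the Gibbs measures}

\begin{lemma}
\label{lem:gap}
Under a liquid Gibbs measure, the probability that $\ell$ given consecutive rungs of a strip are all empty decays faster than any power of $\ell$.
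\end{lemma}

\begin{proof}
We use the following facts from \cite{KOS06}. Under a liquid Gibbs measure every edge of $\LL$ is occupied with positive probability. The occupied edges form a determinantal process, with a kernel $A$ that satisfies $|A(e,f)|\le K/(1+\operatorname{dist}(e,f))$.

Let $\ell\ge2$, let $N$ be the number of occupied rungs among the given ones, and restrict $A$ to these rungs. The absolute row sums of $A$ are at most $K\log\ell$, so $|\tr A^j|\le\ell(K\log\ell)^j$. The $j$th factorial cumulant of $N$ is $(-1)^{j-1}(j-1)!\tr A^j$. The $j$th cumulant is a linear combination of the first $j$ factorial cumulants, so it is $O_j(\ell\log^j\ell)$.

The central moment of order $2k$ is a sum of products of at most $k$ cumulants. It is therefore $O_k(\ell^k\log^{2k}\ell)$. Since $\E[N]\ge c\ell$, Markov's inequality gives $\P(N=0)=O_k(\ell^{-k}\log^{2k}\ell)$ for every $k$.
\end{proof}

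\end{document}
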